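\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\zn}{{\mathbb Z}/n}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\fpbar}{\overline{\mathbb F}_p}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\gA}{{\mathbf A}}
\newcommand{\gD}{{\mathbf D}}
\newcommand{\gR}{{\mathbf R}}
\newcommand{\gS}{{\mathbf S}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\Br}{\operatorname{Bar}}

\begin{document}


\title[The Isomorphism Conjecture in Degree Four]{Friedlander's Isomorphism
Conjecture in Degree Four via Configurations in $\bP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

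The unstable homology of linear groups is commonly studied through
configurations of points in projective space. The Bloch--Wigner sequence
\cite{dupontsah} and Suslin's description of the indecomposable part of $K_3$
\cite{suslinbloch} both arise in this way. Here we show that every invariant
alternating $4$-cocycle on the projective line extends to an invariant cocycle
on the flags of the projective plane. This gives new cases of the following
conjecture \cite{friedmis}, which for $k={\mathbb C}$ is part of Milnor's
conjecture on Lie groups made discrete \cite{milnor}.

\begin{conj}[Friedlander]
Let $G$ be a linear algebraic group over an algebraically closed field $k$, and
let $n$ be invertible in $k$. Then the comparison map
$$
\rho_G: H^i_{\et}(BG_k,\zn)\lra H^i(G(k),\zn)
$$
is bijective for every $i$.
\end{conj}

The earlier results closest to ours establish the conjecture for:

\begin{enumerate}
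\item $k=\fpbar$, and solvable groups over any $k$ \cite{friedmis},
\cite{jardine};

\item the stable classical groups \cite{suslin}, \cite{karoubi};

\item $GL_m$ in degrees $i\le 3$ (see \cite{knudson}, \cite{kw}), and in degree
$4$ when $m\ge 3$ \cite{mirzaii};

\item $GL_m$ in degrees $i\le (5m+1)/3$, as a consequence of the stability
theorem of Galatius, Kupers and Randal-Williams \cite[Theorem F(iii)]{gkrw}.
\end{enumerate}

None of these covers degree $4$ for $GL_2$ or $SL_2$, the degree in which the
second Chern class appears. Morel \cite{morel} has proposed a general approach,
which depends on a weak homotopy invariance property, and the preprint
\cite{amrani} claims the complex case. We know of no confirmed proof along
either line, and we use neither.

Knudson and Walker \cite{kw} used cycles in $BG\times X$ to obtain an exact
sequence
$$
0\to H^4_{\et}(BGL_m,\zn)\to H^4(GL_m(k),\zn)\stackrel{d}{\to}
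{\mathcal H}^4(\Delta^1,GL_m;\zn),
$$
and they conjectured that $d=0$. We prove this for all $m$ as part of a more
general result.

\medskip

\noindent {\bf Theorem \ref{main}.} {\em Let $G$ be a linear algebraic group
over an algebraically closed field $k$, with no simple factor of type $G_2$, and
let $n$ be invertible in $k$. Then $\rho_G$ is bijective for $i\le 4$.}

\medskip

In particular $H_4(SL_2({\mathbb C}),\zn)\cong\zn$, and
$H_4(SL_2({\mathbb C}),\zz)$ is divisible (Corollary \ref{divisible}). The case
of $GL_2$ also has consequences in arbitrarily high degrees: it raises the slope
$5/3$ of \cite{gkrw} to $7/4$.

\medskip

\noindent {\bf Theorem \ref{stable}.} {\em Let $k$ be algebraically closed and
let $m,n\ge 1$. Then
$$
H_i(GL_m(k),GL_{m-1}(k);\zn)=0\qquad\text{for } i<7m/4 .
$$
If $n$ is invertible in $k$, then $\rho_{GL_m}$ is bijective for
$i\le (7m+2)/4$.}

\medskip

We do not prove the full conjecture. It predicts slope $2$ in Theorem
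\ref{stable}, and our arguments leave open both degree $4$ for $G_2$ and degree
$5$ for $SL_2$.

The cocycle is constructed in Section \ref{cocycle}. Section \ref{ss} treats
$GL_2$, with the primes $2$ and $3$ included, and Section \ref{other} passes to
other groups. The stable range is computed in Section \ref{range}.

\medskip

\noindent {\em Sources of the method.} The device of simplifying six points in
the plane by adjoining the intersection of two lines comes from Goncharov's work
on the trilogarithm \cite{goncharov}. The passage from points to flags follows
\cite{goncharovclasses}; see \cite{bbi} for degree three. Kupers, Rudenko and
Sierra \cite{krs} analyze the rational $E_\infty$-homology of general linear
groups in rank $m$ and degree $2m-1$, and the case $m=3$ is the rational
counterpart of our problem. The expectation that a duality governs this case
belongs to that circle of ideas, and we claim no novelty for rational
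coefficients. The use of two copies of the Tits building in Section \ref{other}
and the method of Section \ref{range} are adapted from \cite{gkrw}.

\medskip

\noindent {\em Notation.} The field $k$ is algebraically closed, $\ell$ is a
prime, and $\Lambda=\zz/\ell$. Coefficients not shown are $\Lambda$. When
$\ell$ is invertible in $k$ we fix an isomorphism $\mu_\ell\cong\Lambda$.

\medskip

\noindent {\em Conventions.} Linear algebraic groups are smooth. The simple
factors of $G$ are those of the quotient of its identity component by the
radical.

\section{Construction of the cocycle $\Phi$}\label{cocycle}

In this section $F$ is any field and $A$ is any abelian group. An $s$-cochain on
a set $X$ is a function $X^{s+1}\to A$, and $\delta$ is the usual coboundary. A
cochain is {\em alternating} if it changes sign under transpositions and
vanishes on tuples with a repeated entry. The alternating cochains form a
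subcomplex.

Fix a $PGL_2(F)$-invariant alternating $4$-cocycle $\varphi$ on $\bP^1(F)$. For
any $x\in\bP^1(F)$, the function
$(g_0,\dots,g_4)\mapsto\varphi(g_0x,\dots,g_4x)$ represents a class
$[\varphi]\in H^4(PGL_2(F),A)$. We use the same symbol for its pullback to
$GL_2(F)$.

By invariance, $\varphi$ can be evaluated on five points of any projective line
over $F$. In particular it can be evaluated on five collinear points of $\bP^2$,
or on five lines through a point. If $q\in\bP^2(F)$ is different from
$p_0,\dots,p_4$, we write
$$
\varphi(q\,|\,p_0,\dots,p_4)=\varphi(qp_0,\dots,qp_4).
$$
This is also the value of $\varphi$ on the projections of the $p_i$ from $q$ to
any line not containing $q$.

\subsection{Five points}
Suppose that no three of $p_0,\dots,p_4\in\bP^2(F)$ are collinear, and choose
vectors $v_i\in F^3$ representing them. The space of relations
$$
K=\Big\{\lambda\in F^5:\sum\lambda_iv_i=0\Big\}
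$$
has dimension two. Let $p_i^*\in\bP(K)$ be the point defined by $\lambda_i=0$.
The tuple $(p_0^*,\dots,p_4^*)$ is the classical Gale transform \cite{ep}. Up to
projective equivalence it is independent of the $v_i$ and is unchanged by
$PGL_3(F)$. Its formation commutes with permutations. Hence
$$
\psi(p_0,\dots,p_4)=\begin{cases}
-\varphi(p_0^*,\dots,p_4^*) & \text{if no three of the $p_i$ are collinear,}\\
\varphi(p_0,\dots,p_4) & \text{if all the $p_i$ are collinear,}\\
0 & \text{otherwise}
\end{cases}
$$
is an invariant alternating $4$-cochain on $\bP^2(F)$.

\begin{lemma}\label{gale}
Let $L\ne M$ be lines meeting at $y$. Let $x_1\ne x_2$ lie in $L-\{y\}$, let
$a\ne b$ lie in $M-\{y\}$, and let $c\notin L\cup M$. Then
$$
\psi(c,x_1,x_2,a,b)=-\varphi(c\,|\,y,x_1,x_2,a,b).
$$
\end{lemma}

\begin{proof}
Any collinear triple among $c,x_1,x_2,a,b$ contains $c$. If there is one, both
sides vanish. Otherwise, send a relation in $K$ to the sum of its two terms
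involving $x_1$ and $x_2$. Since $a,b,c$ are not collinear, this gives an
isomorphism $\bP(K)\cong L$. Under it,
$$
c^*=L\cap ab=y,\quad x_1^*=x_2,\quad x_2^*=x_1,\quad a^*=L\cap bc,\quad
b^*=L\cap ac .
$$
This tuple differs by two transpositions from
$(y,x_1,x_2,L\cap ac,L\cap bc)$, which is the projection of $(y,x_1,x_2,a,b)$
from $c$ to $L$.
\end{proof}

\subsection{Six points}

\begin{prop}\label{six}
For any six distinct points of $\bP^2(F)$,
\begin{equation}\label{sixeq}
\delta\psi(p_0,\dots,p_5)=\sum_{i=0}^5(-1)^i
\varphi(p_i\,|\,p_0,\dots,\widehat{p_i},\dots,p_5).
\end{equation}
\end{prop}

\begin{proof}
Let $\Theta$ be the left side minus the right side. It changes sign under
transpositions, so its vanishing depends only on the set $\{p_0,\dots,p_5\}$.
Call the set {\em good} if $\Theta$ vanishes on it. On seven distinct points the
coboundary of the right side of (\ref{sixeq}) is
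$$
\sum_{i=0}^6(-1)^{i+1}(\delta\varphi)
(p_i\,|\,p_0,\dots,\widehat{p_i},\dots,p_6)=0 .
$$
Thus $\delta\Theta=0$. Consequently, if six of the six-element subsets of a set
of seven points are good, then so is the seventh. Note also that the $i$-th term
on the right of (\ref{sixeq}) vanishes whenever $p_i$ belongs to a collinear
triple.

{\em Step 1: a set with at least four points on a line $L$ is good.} If all six
points lie on $L$, the left side is a value of $\delta\varphi$ and every term on
the right is zero. If the tuple is $(a,x_0,\dots,x_4)$ with only $a$ off $L$,
both sides equal $\varphi(x_0,\dots,x_4)$. If it is $(a,b,x_1,\dots,x_4)$ with
exactly $a$ and $b$ off $L$, then every term on the left is zero. The right side
is
$$
\varphi(a\,|\,b,x_1,\dots,x_4)-\varphi(b\,|\,a,x_1,\dots,x_4),
$$
and both of these terms equal $\varphi(L\cap ab,x_1,\dots,x_4)$.

{\em Step 2: a set containing two collinear triples with exactly one common
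point is good.} By Step 1 we may assume that the tuple is $(y,c,x_1,x_2,a,b)$,
with notation as in Lemma \ref{gale}. Each face containing $y$ has a collinear
triple and spans the plane, so $\psi$ vanishes on it. Each point other than $c$
belongs to a collinear triple. Therefore
$$
\Theta=\psi(c,x_1,x_2,a,b)+\varphi(c\,|\,y,x_1,x_2,a,b)=0 .
$$

{\em Step 3: a set containing a collinear triple is good.} Let $x_1,x_2,x_3$ lie
on $L$. We may assume that the other points $a,b,c$ do not. Put $y=L\cap ab$. If
$y$ is one of the $x_i$, Step 2 applies. If not, adjoin $y$ to the set. Removing
$a$, $b$ or $c$ then leaves a set covered by Step 1, and removing an $x_i$
leaves a set covered by Step 2. Hence the original set is good.

{\em Step 4: every set is good.} We may assume that no three points are
collinear. Then $y=p_0p_1\cap p_2p_3$ is a seventh point. Adjoining $y$ and
removing any $p_i$ leaves a set covered by Step 3.
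\end{proof}

\subsection{Flags}
A flag is a pair $f=(p,L)$ consisting of a line $L$ in $\bP^2(F)$ and a point
$p\in L$. For a point $q$, let $qf$ denote the line $qp$ if $q\ne p$, and the
line $L$ if $q=p$. For arbitrary flags $f_i=(p_i,L_i)$, define
$$
\Phi(f_0,\dots,f_4)=\psi(p_0,\dots,p_4)+
\sum_{q\in\{p_0,\dots,p_4\}}\varphi(qf_0,\dots,qf_4).
$$
Each point $q$ is counted once, however often it occurs among the $p_i$. The
cochain $\Phi$ is $GL_3(F)$-invariant.

\begin{theorem}\label{extension}
The cochain $\Phi$ is a cocycle. Its class in $H^4(GL_3(F),A)$ restricts to
$[\varphi]\in H^4(GL_2(F),A)$.
\end{theorem}

\begin{proof}
Consider the contribution of a point $q\in\{p_0,\dots,p_5\}$ to
$\delta\Phi(f_0,\dots,f_5)$. If $q$ occurs at least twice, it occurs in every
face, and it contributes $\delta\varphi(qf_0,\dots,qf_5)=0$. If $q=p_i$ occurs
once, the $i$-th term of this coboundary is missing, so $q$ contributes
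$$
-(-1)^i\varphi(p_i\,|\,p_0,\dots,\widehat{p_i},\dots,p_5).
$$
When the six points are distinct, these terms cancel $\delta\psi$ by Proposition
\ref{six}. When they are not distinct, these terms and $\delta\psi$ all vanish,
because $\varphi$ and $\psi$ are alternating. Thus $\delta\Phi=0$.

The subgroup $GL_2(F)$ fixes $p=[0:0:1]$ and acts in the standard way on the
pencil of lines through $p$. Since
$$
\Phi((p,L_0),\dots,(p,L_4))=\varphi(L_0,\dots,L_4),
$$
the second assertion follows on choosing a base flag of the form $(p,L)$.
\end{proof}

\section{The spectral sequence and the conjecture for $GL_2$}\label{ss}

\subsection{The comparison map}
In this subsection $\ell$ is invertible in $k$. Let $\cE^\bullet(G)$ be the
cohomology of the cone of the comparison map on cochains, so that there is a
long exact sequence
$$
\cdots\to H^i_{\et}(BG_k)\stackrel{\rho_G}{\lra}H^i(G(k))\to\cE^i(G)\to
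H^{i+1}_{\et}(BG_k)\to\cdots .
$$
If these groups vanish in degrees $\le d$ for every prime $\ell$ dividing $n$,
then by d\'evissage so do their analogues for $\zn$. In that case $\rho_G$ is
bijective with $\zn$ coefficients in degrees $\le d$. We use the following known
results.

\begin{enumerate}
\item[(A)] If $G$ is connected, then $\rho_G$ is injective, so that $\cE^i(G)$
is its cokernel. It is bijective if moreover $G$ is solvable or $k=\fpbar$
\cite{friedmis}, \cite{jardine}. It is trivially bijective for finite $G$.

\item[(B)] The ring $H^\bullet(GL(k))$ is polynomial on the Chern classes
\cite{suslin}.

\item[(C)] $H_i(GL_m(k),GL_{m-1}(k))=0$ for $i<5m/3$. This holds also when
$\ell=\operatorname{char}(k)$ \cite[Theorem F(iii)]{gkrw}.
\end{enumerate}

Chern classes come from \'etale cohomology. So (A) and (B) show that
\begin{equation}\label{criterion}
\cE^i(GL_m)=0\quad\text{if } H_i(GL_m(k))\to H_i(GL(k))\text{ is injective.}
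\end{equation}
By (C), this applies when $m=2$ and $i\le3$, and when $m\ge3$ and $i\le5$.

\begin{lemma}\label{devissage}
Let $1\to H\to G\to Q\to1$ be an exact sequence of linear algebraic groups, with
$Q$ connected or finite.
\begin{enumerate}
\item If $\cE^i(H)=\cE^i(Q)=0$ for $i\le d$, then $\cE^i(G)=0$ for $i\le d$.
\item If $\cE^\bullet(H)=0$ and $\cE^i(Q)=0$ for $i<d$, then
$\cE^d(Q)\to\cE^d(G)$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f:BG\to BQ$ be the map of classifying stacks. By smooth base change the
stalk of $Rf_*\Lambda$ is $R\Gamma_{\et}(BH)$, and the comparison map for $G$
factors as
$$
R\Gamma_{\et}(BQ,Rf_*\Lambda)\to R\Gamma(Q(k),R\Gamma_{\et}(BH))\to
R\Gamma(Q(k),R\Gamma(H(k))).
$$
The first arrow is an equivalence if $Q$ is finite. If $Q$ is connected, the
sheaves $R^tf_*\Lambda$ are constant, and the cone of the first arrow is
computed by a spectral sequence with
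$E_2^{s,t}=\cE^s(Q)\otimes H^t_{\et}(BH)$. The cone of the second arrow is
computed by one with $E_2^{s,t}=H^s(Q(k),\cE^t(H))$. Both lie in the first
quadrant, and the two assertions follow.
\end{proof}

Applying (2) to $GL_2\to PGL_2$, one degree at a time, gives
\begin{equation}\label{pgl}
\cE^i(PGL_2)=0\ \text{ for } i\le3,\qquad \cE^4(PGL_2)\cong\cE^4(GL_2).
\end{equation}

\subsection{The action on the projective line}
Now let $\ell$ be any prime, and put $\Gamma=PGL_2(k)$. Let $T\cong k^\times$ be
the diagonal torus, $N$ its normalizer, and $B$ the stabilizer of $\infty$. The
homology of $T$ vanishes in odd degrees. The map $H_\bullet(T)\to H_\bullet(B)$
is bijective; this is clear if $\ell$ is invertible in $k$, and holds in general
by \cite[\S1]{ns}.

Let $X$ be the full simplex on the set $\bP^1(k)$, and let $C_\bullet$ be its
complex of oriented chains over $\Lambda$. Since $X$ is contractible, there is a
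spectral sequence
$$
E^1_{s,t}=H_t(\Gamma,C_s)=\bigoplus_S H_t(\Gamma_S,\Lambda_S)\Longrightarrow
H_{s+t}(\Gamma).
$$
Here $S$ runs over representatives for the orbits of subsets with $s+1$
elements, $\Gamma_S$ is the setwise stabilizer, and $\Lambda_S$ is the
orientation module. Let
$$
e:H_4(\Gamma)\lra H_4((C_\bullet)_\Gamma)
$$
be the edge map. The dual of $(C_\bullet)_\Gamma$ is the complex of invariant
alternating cochains, and the dual of $e$ is the map $\varphi\mapsto[\varphi]$.

\begin{prop}\label{edge}
The kernel of $e$ is contained in the image of $H_4(N)$.
\end{prop}

\begin{proof}
We first show that $E^2_{3,1}=0$. If $S$ has four elements, then $\Gamma_S$ is a
subgroup of the symmetric group on $S$ containing all double transpositions.
Thus $E^1_{3,1}=0$ for $\ell\ge5$.

Suppose $\ell=2$. A Sylow $2$-subgroup of $\Gamma_S$ is generated by double
transpositions and $4$-cycles. Hence $H_1(\Gamma_S)$ is generated by the images
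of the groups $H_1(Z)$, where $Z\subset\Gamma_S$ is cyclic and acts freely on
$S$. Such a $Z$ fixes a point $x\in\bP^1(k)$, necessarily outside $S$. The chain
$[x,S]$ is $Z$-invariant and has boundary $[S]+w$, where $w$ lies in the span of
the four faces containing $x$. That span is a free $\Lambda[Z]$-module. So for
$u\in H_1(Z)$ we have $d^1(u\otimes[x,S])=u\otimes[S]$. It follows that
$d^1:E^1_{4,1}\to E^1_{3,1}$ is onto.

Suppose $\ell=3$. Only sets $S$ stabilized by a group $Z$ of order $3$
contribute. Then $S=S'\cup\{x\}$, where $Z$ permutes $S'$ cyclically and fixes
$x$. These sets form one orbit, since $\Gamma$ is transitive on triples and
$\Gamma_{S'}\cong\Sigma_3$ is transitive on the fixed points of $Z$. So
$E^1_{3,1}$ is spanned by $u\otimes[S]$, where $u$ generates $H_1(Z)$. The three
faces containing $x$ span a free $\Lambda[Z]$-module, and therefore
$d^1(u\otimes[S])=\pm u\otimes[S']$. A transposition acts by $-1$ on both $u$
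and $[S']$, so this class is nonzero in $H_1(\Gamma_{S'},\Lambda_{S'})$. Thus
$d^1$ is injective on $E^1_{3,1}$.

In every case $E^2_{3,1}=0$. The kernel of $e$ is therefore the image of the
equivariant homology group $H_4^\Gamma(X^{(2)})$ of the $2$-skeleton.

After barycentric subdivision, the quotient of $X^{(1)}$ is a single edge, with
vertex groups $B$ and $N$ and edge group $T$. Hence
$H^\Gamma_\bullet(X^{(1)})\cong H_\bullet(N)$. To get $X^{(2)}$ we attach the
orbit of a triangle $\tau$ with stabilizer $\Sigma\cong\Sigma_3$. This gives an
exact sequence
$$
H_4(N)\oplus H_4(\Sigma)\to H_4^\Gamma(X^{(2)})\to H_3^\Sigma(\partial\tau)
\stackrel{j}{\to}H_3(N)\oplus H_3(\Sigma).
$$
We have $H_3^\Sigma(\partial\tau)=H_3(Z')\oplus H_3(Z'')$, where $Z'$ and $Z''$
are the stabilizers of a vertex and of the midpoint of an edge. Both have order
two, so this group vanishes for odd $\ell$. For $\ell=2$, each summand maps
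isomorphically to $H_3(\Sigma)$. The first maps to zero in $H_3(N)$, since the
map factors through $H_3(B)=0$. The second injects into $H_3(N)$, since $Z''$
maps isomorphically to $N/T$. So $j$ is always injective.

Finally, a Sylow $\ell$-subgroup of $\Sigma$ is cyclic, and hence conjugate into
$B$. The image of $H_4(\Sigma)$ in $H_4(\Gamma)$ therefore lies in the image of
$H_4(B)\cong H_4(T)$, and so in that of $H_4(N)$.
\end{proof}

\begin{lemma}\label{chern}
Suppose $\ell$ is invertible in $k$, and let $c\in H^4(\Gamma)$ be the second
Chern class of the adjoint representation. Then the image of
$H^4(\Gamma)\to H^4(N)$ is spanned by the restriction of $c$.
\end{lemma}

\begin{proof}
We have $H^\bullet(T)=\Lambda[x]$, where $x$ is the first Chern class of a root.
For odd $\ell$ the group $H^4(N)$ injects into $H^4(T)$, and $c$ restricts to
the generator $-x^2$.

Let $\ell=2$, and let $V\subset N$ be the four-group of maps
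$z\mapsto\pm z^{\pm1}$. The inclusions of $\mu_{2^\infty}\rtimes\zz/2$ in $N$
and in the compact Lie group $O(2)$ induce isomorphisms on the mod $2$
cohomology of classifying spaces. Under these, $V$ corresponds to the diagonal
subgroup of $O(2)$. Hence $H^\bullet(N)$ injects into
$H^\bullet(V)=\Lambda[a,b]$. The normalizer of $V$ in $\Gamma$ is the octahedral
group, and it induces every automorphism of $V$. So $H^\bullet(\Gamma)$
restricts into the ring of invariants
$$
\Lambda[\,a^2+ab+b^2,\ ab(a+b)\,].
$$
In degree four this ring is spanned by $(a^2+ab+b^2)^2$. That element is the
restriction of $c$, because the adjoint representation restricts to the sum of
the three nontrivial characters of $V$.
\end{proof}

\begin{theorem}\label{gl2}
For every prime $\ell$, the map $H_4(GL_2(k))\to H_4(GL_3(k))$ is injective. If
$\ell$ is invertible in $k$, then $\cE^i(PGL_2)=\cE^i(GL_2)=0$ for $i\le4$.
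\end{theorem}

\begin{proof}
Suppose $\ell$ is invertible in $k$. By (A), an element of $\cE^4(PGL_2)$ is
represented by a class $\alpha\in H^4(\Gamma)$. Since $c$ comes from \'etale
cohomology, Lemma \ref{chern} lets us assume that $\alpha$ restricts to zero on
$N$. By Proposition \ref{edge}, $\alpha$ annihilates the kernel of $e$, so
$\alpha=[\varphi]$ for an invariant alternating cocycle $\varphi$. By Theorem
\ref{extension}, the pullback of $\alpha$ to $GL_2(k)$ extends to $GL_3(k)$. As
$\cE^4(GL_3)=0$, the image of $\alpha$ in $\cE^4(GL_2)$ is zero. Now (\ref{pgl})
gives the second assertion. It follows that $H^4(GL_2(k))$ is spanned by $c_1^2$
and $c_2$. These extend to $GL_3(k)$, which gives the first assertion.

Suppose $\ell=\operatorname{char}(k)$. Then $k^\times$ is uniquely
$\ell$-divisible, so $T$, $B$ and the center of $GL_2(k)$ are acyclic. The
homology of $N$ comes from a subgroup of order two, which is conjugate into $B$.
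By Proposition \ref{edge}, $e$ is injective. Thus every class in
$H^4(GL_2(k))=H^4(\Gamma)$ has the form $[\varphi]$, and extends to $GL_3(k)$.
\end{proof}

\section{Other groups}\label{other}

In this section $\ell$ is invertible in $k$. Let us say that $G$ {\em satisfies
$(*)$} if $\cE^i(G)=0$ for $i\le4$. A purely inseparable isogeny is a universal
homeomorphism and is bijective on $k$-points, so it induces an isomorphism on
$\cE^\bullet$. Together with (A) and Lemma \ref{devissage}, this has two
consequences. First, a connected reductive group satisfies $(*)$ if and only if
its adjoint group does. Second, an arbitrary $G$ satisfies $(*)$ provided its
simple factors do. Types $A_1$ and $A_2$ are therefore settled by Theorem
\ref{gl2} and (\ref{criterion}). Type $B_2$ follows from known results.

\begin{prop}\label{sp4}
The group $Sp_4$ satisfies $(*)$.
\end{prop}

\begin{proof}
Schlichting \cite[Theorem 1.1]{schlichting} proves that
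$H_i(Sp_{2m}(k),Sp_{2m-2}(k);\zz)=0$ for $i<2m$. Hence
$H^i(Sp(k))\cong H^i(Sp_4(k))$ for $i\le4$. By (A), it is enough to know that
$H^\bullet(Sp(k))$ is generated by Chern classes. In characteristic different
from $2$ this is Karoubi's theorem \cite{karoubi}.

In characteristic $2$ the prime $\ell$ is odd, and we argue directly. For a
symplectic space $W$, the diagonal of $W\perp W$ is Lagrangian. The diagonal map
$Sp(W)\to Sp(W\perp W)$ lands in its stabilizer, whose unipotent radical is
acyclic. On homology this map therefore factors through $H_\bullet(GL(W))$.
Stably it is multiplication by $2$ on the infinite loop space $BSp(k)^+$, which
is a mod $\ell$ homology equivalence. So
$H_\bullet(Sp(k))\to H_\bullet(GL(k))$ is injective, and (B) completes the
proof.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a linear algebraic group over an algebraically closed field $k$, with
no simple factor of type $G_2$, and let $n$ be invertible in $k$. Then
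$$
\rho_G:H^i_{\et}(BG_k,\zn)\lra H^i(G(k),\zn)
$$
is bijective for $i\le4$.
\end{theorem}

\begin{proof}
It remains to prove $(*)$ for $G$ simple of rank $r\ge3$. We use induction on
$r$, treating all algebraically closed fields $K$ of characteristic $\ne\ell$ at
once. A proper Levi subgroup of $G$ has simple factors of smaller rank, none of
type $G_2$, so it satisfies $(*)$.

Let $Y(K)$ be the join of two copies of the Tits building of $G(K)$. By the
Solomon--Tits theorem the building is $(r-2)$-connected, so $Y(K)$ is
$(2r-2)$-connected. Since $2r-2\ge4$,
\begin{equation}\label{join}
H^i(G(K))\cong H^i_{G(K)}(Y(K))\qquad(i\le4).
\end{equation}

Regard $G$ as a Chevalley group over $\zz$, with Weyl group $W$ and standard
parabolic subgroups $P_I$. Let $I,J$ be sets of simple roots with $|I|+|J|<2r$.
The scheme $G/P_I\times G/P_J$ has finitely many Bruhat strata $G/H_\sigma$,
where
$$
\sigma=(I,J,w),\qquad w\in W_I\backslash W/W_J,\qquad
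H_\sigma=P_I\cap wP_Jw^{-1}.
$$
Each $H_\sigma$ is the semidirect product of a split unipotent group and a
proper Levi subgroup of $G$. Let $\cY_s$ be the {\em disjoint} union of the
strata with $2r-|I|-|J|=s+1$. After ordering two copies of the set of simple
roots, the projections that enlarge $I$ or $J$ make $\cY_\bullet$ a
semisimplicial $G$-scheme over $\zz$. Its $K$-points are the simplices of
$Y(K)$.

Let $h^\bullet(K)$ be the \'etale cohomology of the Borel construction on
$\cY_\bullet$ over $K$. There is a spectral sequence
\begin{equation}\label{isotropy}
E_1^{s,t}=\bigoplus_{G/H_\sigma\subset\cY_s}H^t_{\et}(BH_{\sigma,K})
\Longrightarrow h^{s+t}(K).
\end{equation}
Similarly, the cone of the comparison map
$h^\bullet(K)\to H^\bullet_{G(K)}(Y(K))$ is computed by a spectral sequence with
$E_1^{s,t}=\bigoplus\cE^t(H_{\sigma,K})$. These terms vanish for $t\le4$, by the
inductive hypothesis and Lemma \ref{devissage}. With (\ref{join}) we obtain
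$$
h^i(K)\cong H^i(G(K))\qquad(i\le4).
$$

Let $p$ be the characteristic of $k$ if this is positive, and any prime $\ne\ell$
otherwise. Let ${\mathcal O}$ be the strict henselization of $\zz$ at $p$; it
maps to both $k$ and $\fpbar$. For a split reductive group $L$, restriction from
$H^\bullet_{\et}(BL_{\mathcal O})$ to any geometric fiber is bijective. This is
the standard consequence of smooth and proper base change for the flag scheme of
$L$; see \cite{fp}. The same then holds for each $H_\sigma$, and by
(\ref{isotropy}) we get $h^i(k)\cong h^i(\fpbar)$. Using (A) over $\fpbar$, we
find for $i\le4$ that
\begin{align*}
\dim H^i(G(k))&=\dim H^i(G(\fpbar))\\
&=\dim H^i_{\et}(BG_{\fpbar})=\dim H^i_{\et}(BG_k).
\end{align*}
These dimensions are finite and $\rho_G$ is injective, so $G$ satisfies $(*)$.
\end{proof}

\begin{cor}\label{divisible}
The Knudson--Walker map $d$ is zero for every $m$. If $k$ has characteristic
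zero, then $H_4(SL_2(k),\zz)$ is divisible.
\end{cor}

\begin{proof}
The first assertion follows from the exact sequence in the introduction. For the
second, Theorem \ref{main} shows that $H_4(SL_2(k),\zz/\ell)$ is
one-dimensional. By the Bloch--Wigner theorem \cite[Appendix A]{dupontsah}, the
group $H_3(SL_2(k),\zz)$ contains ${\mathbb Q}/\zz$, so it has nonzero
$\ell$-torsion. The universal coefficient sequence now forces
$H_4(SL_2(k),\zz)\otimes\zz/\ell=0$ for every $\ell$.
\end{proof}

\section{Calculation of the stable range}\label{range}

Let $\ell$ be any prime. Theorem \ref{gl2} supplies the first case lying outside
the range (C).

\begin{prop}\label{h5}
We have $H_5(GL_3(k),GL_2(k))=0$.
\end{prop}

\begin{proof}
By (C), $H_5(GL_3(k))\cong H_5(GL(k))$. This group vanishes by (B) if $\ell$ is
invertible in $k$. It also vanishes if $\ell=\operatorname{char}(k)$, since the
higher $K$-groups of a perfect field of characteristic $\ell$ are uniquely
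$\ell$-divisible \cite{hiller}. Now apply Theorem \ref{gl2} and the long exact
sequence of the pair.
\end{proof}

To propagate this to higher ranks, we work with chain complexes carrying an
additional grading by rank $m\ge0$. All tensor products are derived. Given real
numbers $\lambda$ and $c$, we say that such a complex $\gA$ {\em has the line
$(\lambda,c)$ through rank $M$} if
$$
H_i(\gA(m))=0\qquad\text{for } 1\le m\le M\text{ and } i<\lambda m+c .
$$
Our $E_\infty$-algebras have the coefficient ring in rank zero, and so are
augmented. We write $\Br\gA=\Lambda\otimes_\gA\Lambda$, which is again such an
algebra.

\begin{lemma}\label{bar}
Let $\gA$ be such an algebra and let $c\ge0$. Then $\gA$ has the line
$(\lambda,c)$ through rank $M$ if and only if $\Br\gA$ has the line
$(\lambda,c+1)$ through rank $M$.
\end{lemma}

\begin{proof}
By induction we may assume that both conditions hold through rank $M-1$. The
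complex $(\Br\gA)(M)$ has a finite filtration whose $j$-th quotient is the sum
of the complexes
$$
(\gA(m_1)\otimes\cdots\otimes\gA(m_j))[j],\qquad
m_1+\cdots+m_j=M,\quad m_1,\dots,m_j\ge1 .
$$
For $j\ge2$ these have no homology in degrees below $\lambda M+c+2$. So
$\gA(M)[1]\to(\Br\gA)(M)$ is an isomorphism on homology in degrees below
$\lambda M+c+1$.
\end{proof}

Direct sum makes $\gR=\bigoplus_m C_\bullet(BGL_m(k))$ an $E_\infty$-algebra.
Passing to $H_0$ gives a map $\gR\to\gS=\Lambda[\sigma]$, with $\sigma$ in rank
one. The cone $\gR/\sigma$ of multiplication by $\sigma$ is an $\gR$-module, and
$$
H_i((\gR/\sigma)(m))=H_i(GL_m(k),GL_{m-1}(k))\qquad(m\ge1).
$$
Let $\gD$ be the $E_\infty$-algebra $\gS\otimes_\gR\Lambda$.

\begin{lemma}\label{module}
The module $\gR/\sigma$ has the line $(\lambda,0)$ through rank $M$ if and only
if $\Br^2\gD$ has the line $(\lambda,3)$ through rank $M$.
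\end{lemma}

\begin{proof}
By Lemma \ref{bar}, the second condition says that $\gD$ has the line
$(\lambda,1)$ through rank $M$. Again we may assume both conditions through rank
$M-1$. The complex $\gS\otimes_\gR\gR/\sigma\simeq\gS/\sigma\simeq\Lambda$ is
acyclic in rank $M$. Filtering $\gR/\sigma$ by rank gives this acyclic complex a
finite filtration with quotients
$$
\gD(M-j)\otimes(\gR/\sigma)(j),\qquad 0\le j\le M .
$$
The term $j=M$ is a subcomplex and the term $j=0$ is a quotient. The other terms
have no homology in degrees below $\lambda M+1$. It follows that
$H_{i+1}(\gD(M))\cong H_i((\gR/\sigma)(M))$ for $i<\lambda M$.
\end{proof}

We next quote the calculation of $E_2$-homology from
\cite[Theorem C and \S1.2]{gkrw}. Write $\gR_\zz$ for the integral version of
$\gR$ and $\mathrm{St}_m$ for the Steinberg module. Then
$$
H_i((\Br^2\gR_\zz)(m))\cong
H_{i-2m}(GL_m(k),\mathrm{St}_m\otimes\mathrm{St}_m).
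$$
In particular these groups vanish for $i<2m$. For $i=2m$ they are infinite
cyclic, and under direct sum they form a divided power algebra on a generator of
rank one.

The entire homology of $\Br^2\zz[\sigma]$ is a divided power algebra on a
generator of rank one and degree two. The map
$\Br^2\gR_\zz\to\Br^2\zz[\sigma]$ matches the generators. Since divided power
algebras over $\zz$ are torsion free, it is bijective in rank $m$ and degree
$2m$ for all $m$. Reducing mod $\ell$, we see that the cone ${\mathbf C}$ of
$\Br^2\gR\to\Br^2\gS$ is acyclic in rank zero and has the line $(2,2)$ in all
ranks.

The functor $\Br$ preserves pushouts of augmented $E_\infty$-algebras, so
$$
\Br^2\gD\simeq\Br^2\gS\otimes_{\Br^2\gR}\Lambda .
$$
The positive rank part of this algebra is
${\mathbf C}\otimes_{\Br^2\gR}\Lambda$. Since $\Br^2\gR$ has the line $(2,0)$,
the bar resolution for this tensor product gives
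\begin{equation}\label{slopetwo}
H_i((\Br^2\gD)(m))=0\qquad\text{for } m\ge1\text{ and } i<2m+2 .
\end{equation}

\begin{theorem}\label{stable}
Let $k$ be algebraically closed and let $m,n\ge1$. Then
$$
H_i(GL_m(k),GL_{m-1}(k);\zn)=0\qquad\text{for } i<7m/4 .
$$
If $n$ is invertible in $k$, then $\rho_{GL_m}$ is bijective for
$i\le(7m+2)/4$.
\end{theorem}

\begin{proof}
By d\'evissage we may take $n=\ell$. For $m=1,2,3$ the asserted ranges are
$i\le1$, $i\le3$ and $i\le5$. These are covered by (C) and Proposition \ref{h5}.
By Lemma \ref{module}, $\Br^2\gD$ has the line $(7/4,3)$ through rank $3$. For
$m\ge4$ we have
$$
7m/4+3\le2m+2,
$$
so (\ref{slopetwo}) shows that it has this line in all ranks. A second
application of Lemma \ref{module} proves the first assertion.

It follows that $H_i(GL_m(k))\to H_i(GL(k))$ is injective when $i+1<7(m+1)/4$,
that is, when $i\le(7m+2)/4$. The second assertion now follows from
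(\ref{criterion}).
\end{proof}

\end{document}
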